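# The scaling exponent of near-optimal matchings in the plane is 8/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the optimal assignment between two independent uniform samples in a square, under the quadratic cost. Aldous and Percus proposed to classify random optimization problems by the extra cost of changing a fraction $\delta$ of the optimal solution, and predicted that this cost is of order $\delta^3$ for matching. We prove that for planar bipartite matching it is $\delta^{8/3+o(1)}$. The proof rests on a change of variables showing that, given the prices, the tight pairs form a weighted uniform spanning tree. This remains true, up to local factors, when some agents are required to strictly prefer their partners. The exponent then follows from arm estimates for the tree.

## 1 Introduction

Random assignment problems are studied in probability (Aldous, 2001), in statistical physics (Mézard and Parisi, 1985) and in analysis (Ambrosio et al., 2019). Two populations are drawn at random and paired so as to minimize a total cost. Most results concern the value of this minimum. We are concerned with its stability: how much must one pay to give new partners to a fraction $\delta$ of the agents?

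Aldous and Percus (2003) argued that the answer is a power of $\delta$, whose exponent defines a universality class. Work on this question and on the underlying geometry falls into three groups.

*Spanning trees.* For the minimum spanning tree the exponent is 2, as proved by Aldous et al. (2008).

*Matchings and tours.* From cavity calculations and simulations of non-bipartite models, Aldous and Percus (2003) predicted the exponent 3, independently of the dimension. Excitations of planar lattice matchings were studied numerically by Caracciolo et al. (2021).

*Assignment trees.* Caracciolo et al. (2026) showed that the optimal matchings obtained by deleting one point together form a spanning tree. For the planar quadratic cost, they conjectured that it behaves asymptotically like the uniform spanning tree. On the square lattice, the branches of the latter have growth exponent $5/4$ (Kenyon, 2000).

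In this paper we determine the Aldous–Percus exponent of planar bipartite matching with quadratic cost. It is $8/3$, so the value 3 is not universal among matching problems. The picture behind this number is that a box of side $r$ contains a rearrangement of about $r^{5/4}$ agents at a cost of order one. A fraction $r^{-3/4}$ of the agents can thus be moved at a cost $r^{-2}$ per agent. The main difficulty is to show that no combination of rearrangements does better.

Section 2 states the result and gives the law of the prices. Section 3 studies the associated random walks, and Section 4 estimates arm probabilities. Section 5 applies these estimates to near-optimal matchings, and Section 6 concludes.

## 2 The model

### 2.1 Optimal and near-optimal matchings

Let the *sites* $x_1,\dots,x_n$ and the *points* $y_1,\dots,y_n$ be independent and uniform in $Q=[0,\sqrt n]^2$. A permutation $\pi$ costs $\frac12\sum_i|x_i-y_{\pi(i)}|^2$. Let $\Delta(\pi)$ be its excess over the optimal cost, and $d(\pi)$ the number of sites at which it differs from the optimal permutation. Define
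$$
G_n(\lambda)=\frac1n\,\mathbb E\max_\pi\{\lambda d(\pi)-\Delta(\pi)\},\qquad
e_n(\delta)=\frac1n\inf\{\mathbb E\Delta(\pi):\mathbb E\,d(\pi)\ge\delta n\}.
$$
The infimum is over random permutations, which may depend on the sample. The function $G_n$ is the Lagrangian form of the problem.

**Theorem.** *Let $\eta>0$. For all small enough $\lambda$ and $\delta$, and then for all large enough $n$,*
$$
\lambda^{8/5+\eta}\le G_n(\lambda)\le\lambda^{8/5-\eta},\qquad
\delta^{8/3+\eta}\le e_n(\delta)\le\delta^{8/3-\eta}.
$$

It suffices to prove the bounds on $G_n$. Indeed, $e_n(\delta)\ge\lambda\delta-G_n(\lambda)$ for every $\lambda$. Conversely, a maximizer $\pi_\lambda$ satisfies $\Delta\le\lambda d$ and $\mathbb E\,d\ge nG_n/\lambda$. Mixing it with the optimum gives $e_n(\delta)\le\lambda\delta$ whenever $\delta\le G_n(\lambda)/\lambda$.

By Markov's inequality, the lower bound also holds sample by sample. With probability tending to one as $n\to\infty$ and then $\delta\to0$, every $\pi$ with $d(\pi)\ge\delta n$ has $\Delta(\pi)\ge\delta^{8/3+\eta}n$.

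Throughout, $\tau>0$ is small and fixed, and
$$R=1/\lambda,\qquad\theta=R^\tau .$$
We take $R$ large given $\tau$, and $n$ large given $R$. In $\theta^C$, the exponent is an absolute constant that may change from line to line. Logarithms of $R$ and constants depending on $\tau$ are absorbed in $\theta$.

### 2.2 Prices and spanning trees

Relabel the points so that $y_i$ is the optimal partner of $x_i$. Give the arc $i\to k$ the cost $\langle x_i-x_k,y_i\rangle$. A permutation is then a union of disjoint cycles, and $\Delta$ is their total cost. The *girth* $g_i$ is the least cost of a cycle through $i$.

For prices $\psi\in\mathbb R^n$, taken modulo constants, let
$$\ell_i(y)=\langle x_i,y\rangle-\psi_i,\qquad \varphi=\max_i\ell_i,\qquad C_i=\{y\in Q:\ell_i(y)=\varphi(y)\}.$$
The *reduced cost* of $i\to k$ is $\ell_i(y_i)-\ell_k(y_i)$. The prices are *feasible* if all reduced costs are nonnegative, that is, if $y_i\in C_i$ for all $i$.

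The *primal network* joins $i$ and $k$ when their cells share an edge, with conductance
$$w_{ik}=\frac{\operatorname{length}(C_i\cap C_k)}{|x_i-x_k|}.$$
The *dual network* consists of the edges of the cells, with conductances $1/w_{ik}$ and with $\partial Q$ wired to one vertex. A *uniform spanning tree* (UST) is drawn with probability proportional to the product of its conductances. The complement of a primal UST is a dual UST.

Fix a root $o$ and *margins* $u_i\ge0$, with $u_o=0$. Call them *admissible* if every cycle costs more than the sum of its margins. In that case, let $\psi_i$ be the least cost of a path from $i$ to $o$, after subtracting $u_j$ from the arcs leaving each site $j$. These prices are feasible. The shortest paths form a tree $T$, and we write $p(i)$ for the parent of $i$.

The point $y_i$ lies on the side facing $p(i)$ of the shrunken cell $\{y\in Q:\ell_i\ge\ell_k+u_i\text{ for all }k\ne i\}$. Let $w^{u}_{ik}$ be the length of the side facing $k$, divided by $|x_i-x_k|$. Put $c_n=n!/n^n$. Prices below range over those for which all cells have positive area.

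**Proposition 1.** *Condition on the sites.*

*(a) On the event that the margins are admissible, $(\psi,T)$ has density at most $c_n|C_o|\prod_{i\ne o}w^u_{i\,p(i)}$. Equality holds when $u=0$.*

*(b) The measure $\mathbb P_0=c_n\prod_{e\in T}w_e\,d\psi$ is a probability. Under it, $T$ is a UST given $\psi$, and $(|C_i|/n)_i$ is uniform on the simplex.*

*(c) Let $\kappa_{pq}$ be the least cost of a closed walk through $p$ and $q$. For any set $E$ of prices,*
$$
\mathbb E\big[\kappa_{pq};\ \text{all feasible prices lie in }E\big]\le\mathbb E_0\big[|C_p||C_q|\,R_{\rm eff}(p,q);\ \psi\in E\big],
$$
*where $R_{\rm eff}$ is effective resistance in the primal network.*

*(d) Put a margin at a single site $i\neq o$, and let it increase to $g_i$. Almost surely, the cheapest cycle through $i$ consists of arcs of the limiting tree and one further tight arc $a\to c$. On $\{a\ne o\}$, the density of $(\psi,g_i,T,a,c)$ is bounded as in (a), with the factor of $a$ replaced by $1/(2A)$. Here $A$ is the area of the triangle $x_ax_{p(a)}x_c$.*

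*Proof.* The relabelled points have density $c_n$ on the set where the identity is optimal.

(a) Fix $T$. For $i\ne o$, the component of $y_i$ along $x_i-x_{p(i)}$ equals
$$\frac{\psi_i-\psi_{p(i)}+u_i}{|x_i-x_{p(i)}|}.$$
Since $T$ is a tree, the map from $\psi$ to these numerators is unimodular. Integrate the other component of each $y_i$ along its side, and $y_o$ over $C_o$. This gives the bound. When $u=0$, every such configuration makes the identity optimal and has $(\psi,T)$ as its prices and tree, so equality holds.

(b) Average (a) over $o$, using $\sum_o|C_o|=n$. This proves the first two claims. The map from prices to areas is a $C^1$ bijection onto the open simplex, and $\partial|C_i|/\partial\psi_k=w_{ik}$ for $k\ne i$ (Kitagawa et al., 2019). By the matrix-tree theorem, its Jacobian is $\sum_T\prod_{e\in T} w_e$. Hence the areas have constant density.

(c) The feasible values of $\psi_p-\psi_q$ form an interval of length $\kappa_{pq}$. For each value, define the other prices by shortest paths to $\{p,q\}$. Repeat (a) with this value as one more variable. The density is at most $c_n|C_p||C_q|\prod_{e\in F}w_e$, where $F$ is a spanning forest with two components rooted at $p$ and $q$. Sum over $F$ and apply Kirchhoff's formula.

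(d) Two tight arcs outside the tree would yield, after eliminating $g_i$, a nonzero integer circulation of zero cost. This is a null event. The cheapest cycle through $i$ is tight in the limit, so it contains the only such arc. It uses the margin exactly once, so the map from $(\psi,g_i)$ to the $n$ numerators is again unimodular. Both coordinates of $y_a$ are now prescribed, with Jacobian $1/(2A)$. ∎

### 2.3 Local regularity

The *bulk* is the set of locations at distance at least $n^{0.45}$ from $\partial Q$. Prices are *regular at $z$* if the following conditions hold in $B(z,30R)$.

1. Each disc of radius $\theta$ contains at most $\theta^3$ sites, and each triangle of sites has area at least $R^{-20}$.
2. For some vector $b$, each site satisfies $C_i\subset B(x_i-b,\theta)$, and these cells cover $B(z-b,29R)$.

We suppress the translation $b$ when passing between the two networks.

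**Proposition 2.** *For $z$ in the bulk, with probability at least $1-R^{-10}$, all feasible prices are regular at $z$.*

The proof adapts the harmonic approximation scheme of Goldman et al. (2021).

*Proof.* Condition 1 follows from a union bound. For condition 2, first take $\psi$ with law $\mathbb P_0$. The map $S=\nabla\varphi$ is the optimal map from Lebesgue measure to $\mu=\sum_i|C_i|\delta_{x_i}$. Put $\sigma=\tau/10$.

*Step 1: a competitor.* By Proposition 1(b), the areas are normalized independent exponential variables. Consider a square of side $s$. By Bernstein's inequality, outside an event of probability $e^{-s^{c}}$, each dyadic subrectangle of area $a\ge s^\sigma$ has mass $a+O(s^{\sigma/4}\sqrt a)$.

Passing from one dyadic average of $\mu$ to the next therefore moves mass by $O(s^{\sigma/4})$, as in Ajtai et al. (1984). After a slight dilation, the restriction of $\mu$ to the square is coupled to Lebesgue measure with displacements $O(s^\sigma)$. We assume this for $Q$ and for all the squares used below. In particular, $\int_Q|S(y)-y|^2dy\le n^{1+\sigma}$.

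*Step 2: one step of improvement.* Fix a center $z'$. Let $M(s)$ be the infimum over $b$ of the mean of $|S(y)-y-b|^2$ on $B(z'-b,s)\subset Q$. We claim that there are $K$ and $\beta>0$ such that
$$
\max\{M(s),\,s^{2\sigma}/\beta^2\}\le m\le\beta^2s^2\quad\Longrightarrow\quad M(s/K)\le m/K .
$$

Rescale to $s=1$ and $z'=b=0$, and argue along a sequence with $\beta\to0$. Write $f=\varphi-|y|^2/2$ and $v=\nabla f=S-\mathrm{id}$. Since $S$ is monotone, smallness of $v$ in $L^2$ gives $v\to0$ uniformly on $B(0,3/4)$.

Composing $S$ with the competitor gives a coupling $(y,y')$ whose two marginals are Lebesgue measure on $B(0,1/2)$. It satisfies $|y'-y-v(y)|\le\rho$, with $\rho^2=o(m)$. Convexity of $\varphi$ gives
$$
f(y')-f(y)\ge\tfrac12\big(|v(y)|^2-\rho^2\big).\tag{1}
$$
For a smooth test function $\chi$, expand the identity $\int(\chi(y')-\chi(y))=0$. This gives $\int\nabla\chi\cdot v=O(\rho+m)$. By Rellich's theorem, $f/\sqrt m$ converges in $L^2$, modulo constants and along a subsequence, to a harmonic function $U$ of bounded energy.

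Subtract from $f$ the tangent plane of $\sqrt m\,U$ at $0$, and translate $y'$ by minus its gradient. Inequality (1) is preserved. Let $\zeta$ equal $1$ on $B(0,2/K)$ and vanish outside $B(0,3/K)$. Insert (1) into
$$\int\big(\zeta^2f(y')-\zeta^2f(y)\big)=0$$
and apply the Cauchy–Schwarz inequality. We obtain
$$
\int_{B(0,1.5/K)}|v|^2\le CK^2\int_{B(0,4/K)}f^2+o(m)\le\big(CK^{-4}+o(1)\big)m .
$$
Hence $M(1/K)\le CK^{-2}m$, and the claim holds for large $K$.

*Step 3: iteration.* Start from $s=n^{0.44}$, where $M(s)=O(n^{0.12+\sigma})$. The claim gives $M(s)=O(s^{2\sigma})$ for $R^\sigma\le s\le100R$. Apply this at every center of a unit grid near $z$.

The translations at consecutive scales differ by $O(R^\sigma)$, and so do those of different centers at scale $100R$. By monotonicity, a single $b$ therefore satisfies condition 2 in a larger disc, with $R^{2\sigma}$ in place of $\theta$. In particular, $|y_i-x_i+b|\le R^{2\sigma}$ there.

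Any feasible prices give a monotone map taking $y_i$ to $x_i$, and the sites are $R^{2\sigma}$-dense. Condition 2 follows for all feasible prices. ∎

## 3 Random walks on regular networks

Call a planar network *regular* in a disc if the following hold there.

- Its edges are the creases of a convex piecewise affine function $F$, and $|\nabla F(y)-y-b|\le C\theta$ for some $b$.
- The conductance $c_e$ is the jump of $\nabla F$ across $e$, divided by the length $|e|$.
- Each disc of radius $\theta$ meets at most $\theta^C$ edges.

For regular prices, both of our networks are regular. The function $F$ is $\varphi$ for the dual network, and the Legendre transform of $\varphi$ for the primal one.

Faces have diameter $O(\theta)$. The measure $\Delta F$ gives mass $c_e|e|^2$ to the edge $e$, so
$$
\sum_{e\subset B(z,\rho)}c_e|e|^2\le C\rho^2\qquad(\rho\ge\theta).\tag{2}
$$

In Sections 3 and 4, the network is regular in $B(z,20R)$ and arbitrary elsewhere. Limits are taken as $R\to\infty$, after rescaling by a radius $\rho\ge\theta^2$. Passing to subsequences makes all the statements uniform.

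### 3.1 Harmonic functions

General results of the following kind are due to Basok et al. (2025). We prove what we need.

**Proposition 3.**

*(a) Bounded discrete harmonic functions converge locally uniformly, along subsequences, to harmonic functions. Solutions of Dirichlet problems converge, for piecewise smooth Lipschitz domains and piecewise continuous data.*

*(b) Suppose a connected set crosses an annulus of ratio 2. A walk started in the annulus hits the set, before leaving a larger annulus, with probability at least $c>0$.*

*(c) The Harnack inequality holds with a uniform constant.*

*Proof.* Let $0\le f\le1$ be subharmonic in $B(z,s)$. Suppose $f$ vanishes on a path from $B(z,\rho)$ to the outside of $B(z,s)$. We claim that
$$
f\le C/\sqrt{\log(s/\rho)}\quad\text{on }B(z,\rho).\tag{3}
$$

By Caccioppoli's inequality and (2), the energy of $f$ in $B(z,s/2)$ is bounded. By the maximum principle, each $u\in B(z,\rho)$ is joined to the outside by a path on which $f\ge f(u)$.

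For $2\rho<t<s/4$, consider the union of the faces with $|\nabla F-b-z|<t$. The outer boundary of its central component meets both paths, so $f$ varies by at least $f(u)$ along it. Integrate against $dt/t$ and apply the Cauchy–Schwarz inequality. By (2), the dual energy of $\log|\nabla F-b-z|$ on this range is $O(\log(s/\rho))$. This proves (3).

Applied to $(h-h(u))_+$, inequality (3) gives equicontinuity of bounded harmonic functions $h$. It also gives continuity at the boundary in Dirichlet problems.

To identify the limits, extend $h$ linearly along edges. At each vertex, the unit tangents $t_e$ satisfy $\sum_ec_e|e|t_e=0$. Two integrations by parts then give
$$\int h\,\operatorname{cof}(D^2F):D^2\chi=0$$
for every test function $\chi$. The measures $D^2F$ converge weakly to the identity, so every limit is harmonic. This proves (a).

For (b), the walk reaches a small disc centered on the set with probability bounded below, by (a). From there, (3) applies. For (c), let $h$ be positive and harmonic. It is at least $h(u)$ along a path from $u$ to the boundary, and the walk hits that path with probability bounded below. ∎

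By (a), a walk at distance at least $\rho$ from $z$ reaches distance $K\rho$ before entering $B(z,0.9\rho)$ with probability at least $c/\log K$. Iterating with a large $K$ gives
$$
\mathbb P\big(\text{it reaches distance }s\text{ before entering }B(z,0.9\rho)\big)\ge\theta^{-2}\qquad(s\le10R).\tag{4}
$$

### 3.2 Spinors and loops

Let $P$ be the transition matrix. Take $z$ inside a face, and change the sign of $P$ on the edges crossing a fixed ray from $z$. Call the result $P^\sigma$. A *spinor* is a solution of $h=P^\sigma h$. Its absolute value is subharmonic.

In the next two propositions, the edges meeting $B(z,t)$ may be deleted, where $t\ge\theta$. Spinors may also be set to zero at some vertices of that disc. All scales considered are at least $\theta t$.

**Proposition 4.** *There is $K=K(\tau)$ with the following properties. Let $h$ be a spinor, and write $M(\rho)=\max_{B(z,\rho)}|h|$.*

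*(a) $M(\rho/K)\le K^{-1/2+\tau}M(\rho)$.*

*(b) If $M(\rho/K)\ge M(\rho)/K$, then $M(\rho/K^2)\ge K^{-1/2-\tau}M(\rho/K)$.*

*(c) The oscillation of a harmonic function on $B(z,\rho/K)$ is at most $K^{-1+\tau}$ times its oscillation on $B(z,\rho)$.*

*Proof.* Normalize $M(\rho)=1$ and pass to a limit. The limit is a bounded spinor in the punctured unit disc, so it equals $\operatorname{Re}(a\sqrt y)+O(|y|^{3/2})$ with $|a|\le C$. This gives (a).

Under the hypothesis of (b), we have $|a|\ge K^{-1/2}/2$. The first term then dominates at both smaller radii, which gives (b). In (c), the limit has a removable singularity and is therefore Lipschitz near the center. ∎

Give each rooted loop the product of its transition probabilities, divided by its length. A loop is *odd* if its winding number about $z$ is odd.

**Proposition 5.** *Let $\rho\le s\le5R$. The odd loops contained in $B(z,s)\setminus B(z,\rho)$ have mass at least $\frac18\log(s/\rho)-C\log\theta$. The odd loops contained in $B(z,s)$ but not in $B(z,\rho)$ have mass at most $\frac18\log(s/\rho)+C\log\theta$.*

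*Proof.* Let $A_1$ and $A_2$ be disjoint closed annuli or annular sectors, inside a fixed disc or annulus $D$. The loops in $D$ meeting both sets have mass
$$\sum_{j\ge1}\frac1j\operatorname{tr}(K_1K_2)^j,$$
where $K_1$ and $K_2$ are the hitting kernels between the two sets. Passing to the double cover separates odd from even loops. The same formula holds for the Brownian loop measure (Lawler and Werner, 2004; Dubédat, 2009).

By Harnack's inequality and equicontinuity, moving the starting point slightly changes each entry of a kernel by a factor close to one. Each trace is therefore approximated by a finite sum of products of harmonic measures of short arcs. These converge by Proposition 3(a). Harnack's inequality also bounds the $j$-th trace by $C(1-c)^j$. So the masses converge to their Brownian values.

In an annulus of modulus $L$, separation of variables shows that the Brownian loops of winding number $k\ne0$ have mass $|k|^{-1}\sum_{j\ge1}e^{-2\pi^2|k|j/L}$. The odd ones therefore have mass
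$$\sum_{j\ge1}\log\coth(\pi^2j/L)=(1+o(1))\,L/8\qquad(L\to\infty).$$

Every odd loop in an annulus meets two opposite sectors. Summing over disjoint annuli of a large fixed ratio $K$ gives the lower bound.

For the upper bound, consider an odd loop in $B(z,Kr)$ that leaves $B(z,r)$. Either it avoids $B(z,r/2)$, or it meets thin annuli at radii $0.6r$ and $0.9r$. In the limit, the first class has mass at most $(\frac18+o(1))\log K$. The second has mass $O(\log\log K)$, by Fourier expansion of the kernels between circles. Sum over the scales. ∎

## 4 Arm probabilities

We generate the UST by Wilson's algorithm (Wilson, 1996). The *branch* of a vertex is its tree path to the root. We also use monotonicity: identifying vertices makes the UST stochastically smaller on the remaining edges (Feder and Mihail, 1992; Lyons and Peres, 2016, Chapter 10).

Let $D$ be a set of vertices, and let $M$ be $P$ or $P^\sigma$. Let $H^M(u,b)$ be the total $M$-weight of the walks from $u$ that leave $D$ through the edge $b$. For disjoint simple paths $\eta=(\eta_1,\dots,\eta_k)$, put
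$$
W^M_D(\eta)=\Big(\prod_{\text{steps of }\eta}M\Big)\frac{\det(I-M)_{D\setminus\eta}}{\det(I-M)_D},
$$
where the last vertex of each path is not removed from $D$. The identity of Fomin (2001) states that
$$
\det\big[H^M(u_i,b_j)\big]=\sum_\eta\operatorname{sgn}(\eta)\,W^M_D(\eta).\tag{5}
$$
The sum is over disjoint paths from the $u_i$ to the $b_j$, and $\operatorname{sgn}(\eta)$ is the sign of the induced permutation.

Write $W_D=W_D^P$. For paths that exit $D$, this is the probability that they are the branches of the $u_i$ when the outside of $D$ is wired. Expanding the logarithms of the determinants gives
$$
W_D^{P^\sigma}(\eta)=\pm\,e^{-2m(\eta)}\,W_D(\eta),\tag{6}
$$
where $m(\eta)$ is the mass of the odd loops in $D$ that meet $\eta$. This use of spinors and odd loops is due to Lawler (2014).

We need one more inequality. Let $u,v\in B(z,\rho/\theta)$, with the root outside $B(z,\rho)$. Let $\alpha$ be the branch of $u$, stopped on leaving $B(z,\rho)$. Then
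$$
\mathbb E\,\mathbb P_v\big(\text{leave }B(z,\rho)\text{ before hitting }\alpha\big)\le2\,\mathbb P\big(u,v\text{ are not connected within }B(z,\rho/\theta)\big).\tag{7}
$$
To see this, note that after leaving $B(z,\rho)$, the walk from $v$ hits $\alpha$ before it re-enters $B(z,\rho/\theta)$ with probability at least $1/2$, by Proposition 3(b). Its first visit to the full branch of $u$ is then either beyond $\alpha$ or outside the smaller disc.

### 4.1 Upper bounds

Let $\mathcal A_k(z;t,s)$ be the event that $k$ vertices of $B(z,t)$ lie in distinct components of the tree restricted to $B(z,s)$.

**Proposition 6.** *Let $\theta^4\le t\le s\le5R$. Condition on all edges that meet $B(z,t)$ or miss $B(z,s)$. Then*
$$
\mathbb P\big(\mathcal A_2(z;t,s)\big)\le\theta^C(t/s)^{3/4},\qquad
\mathbb P\big(\mathcal A_3(z;\theta^4,s)\big)\le\theta^Cs^{-2},
$$
*where $t=\theta^4$ in the second bound.*

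*Proof.* The events are decreasing, so we may wire the outside of $B(z,s)$. They then imply that $k$ disjoint paths cross the annulus. This is an increasing event, so we may delete the edges meeting $B(z,t)$ and discard any pieces cut off. The deletion creates a face containing $z$, which we call the hole. We must bound the probability that $k$ vertices on its boundary have disjoint branches. Let $D$ be the set of remaining vertices in $B(z,s)$.

*Three arms.* There are at most $\theta^C$ triples. By planarity, disjoint paths preserve cyclic order, so for given exits all terms of (5) with $M=P$ have the same sign. Subtract the first row from the other two and sum over the exits. The probability for a given triple is at most
$$C\prod_{i=2,3}\|H^P(u_i,\cdot)-H^P(u_1,\cdot)\|_1\le\theta^Cs^{-2},$$
by Proposition 4(c).

*Two arms.* Some consecutive vertices $u,v$ of the hole have disjoint branches. Put $\rho=2\theta t$. Split the branches at their first vertices $a_1,a_2$ outside $B(z,\rho)$, into initial parts $\alpha=(\alpha_1,\alpha_2)$ and remainders $\beta$. Let $S$ be the set of vertices of $\alpha$ other than $a_1,a_2$. The weight of the two branches is $W_D(\alpha)W_{D\setminus S}(\beta)$.

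Fix $\alpha$, and join $u$ to $v$ inside the hole. Together with the branches, this arc forms a crosscut of the disc, and $z$ lies on a fixed side of it. The parity of the number of crossings of the ray is therefore determined by the ordered pair of exits. It changes when the exits are exchanged. So for given exits, all terms of (5) in $D\setminus S$ with $M=P^\sigma$ have the same sign.

The odd loops that avoid $S$ surround $S$, so they are not contained in $B(z,\rho/2)$. By (6) and Proposition 5,
$$
\sum_\beta W_{D\setminus S}(\beta)\le\theta^C(s/t)^{1/4}\prod_{i=1,2}\sum_b\big|H^{P^\sigma}(a_i,b)\big| ,
$$
where $b$ ranges over the exits from $B(z,s)$.

Each sum over $b$ is the value at $a_i$ of a spinor bounded by one and vanishing on $S$. By Proposition 4(a) and (4), it is at most $\theta^C(t/s)^{1/2}E_i$. Here $E_i$ is the probability that a walk from $a_i$ leaves $B(z,s)$ before hitting $S$.

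The quantity $W_D(\alpha_1)E_1$ is at most the probability that the branch of $u$ begins with $\alpha_1$. The sum of $W_{D\setminus\alpha_1}(\alpha_2)E_2$ over $\alpha_2$ is at most the probability that a walk from $v$ leaves $B(z,\rho)$ before hitting $\alpha_1$. By (7) and planarity,
$$\sum_{u,v}\sum_\alpha W_D(\alpha)E_1E_2\le2\,\mathbb EN,$$
where $N$ is the number of components of the tree in $B(z,2t)$ that meet the hole.

It remains to show $\mathbb EN\le\theta^C$. We use the net argument of Schramm (2000). Start Wilson's algorithm from a net of spacing $t/\theta^2$ in the annulus between radii $1.2t$ and $1.8t$. By Proposition 3(b), outside an event of probability $R^Ce^{-c\theta}$, every branch from the hole merges with a net branch before reaching radius $1.5t$. So $N$ is at most the number of crossings from radius $1.5t$ to radius $2t$ made by the $\theta^C$ net branches. By (4), each branch makes $O(\theta^2)$ such crossings on average. ∎

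Suppose that two distinct components of the tree restricted to an annulus both cross it. Either they are not joined inside the outer circle, or a tree path passes through the inner disc. So $\mathcal A_2$ occurs for the tree or for its dual, up to a factor 2 in the radii. Conditionally on all edges outside the annulus, we obtain
$$
\mathbb P\big(\text{two components cross the annulus of radii }t<s\big)\le\theta^C(t/s)^{3/4}.\tag{8}
$$

### 4.2 A lower bound

**Proposition 7.** *For $\theta^{C}\le s\le R$, we have $\mathbb P\big(\mathcal A_2(z;\theta^3,s/\theta)\big)\ge\theta^{-C}s^{-3/4}$.*

*Proof.* First wire the outside of $D=B(z,4s)$. Let $I_1$ and $I_2$ be disjoint boundary arcs that avoid the ray, and put $h_j=H^{P^\sigma}(\cdot,I_j)$.

The $\sqrt y$ coefficient of the limit of $h_j$ is proportional to $\int_{I_j}e^{-i\phi/2}d\phi$. These two numbers are linearly independent over $\mathbb R$. So every unit linear combination of $h_1,h_2$ satisfies the hypothesis of Proposition 4(b) at a fixed fraction of the radius $s$. By iteration, its maximum on $B(z,\theta^3)$ is at least $\theta^{-C}s^{-1/2}$.

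Choose $u$ in this disc maximizing $h_1^2+h_2^2$. Then choose $v$ maximizing the absolute value of the combination that vanishes at $u$. This gives
$$|h_1(u)h_2(v)-h_1(v)h_2(u)|\ge\theta^{-C}s^{-1}.$$
Every odd loop avoiding $B(z,2\theta^3)$ meets the branch of $u$. By (5), (6) and Proposition 5, the two branches are disjoint with probability at least $\theta^{-C}s^{-3/4}$.

We now remove the wiring, by a comparison in the spirit of Masson (2009). Root the actual tree outside $B(z,8s)$. Let $\alpha$ be a possible initial part of the branch of $u$, up to its exit from $B(z,s)$. Let $h$ be the probability of reaching the root before hitting $\alpha$, with the tip of $\alpha$ excluded.

The probability of $\alpha$ is a product of three factors: its transition probabilities, the determinant of the Green matrix on $\alpha$, and an escape probability from its tip. Compare these with their values in the wired disc.

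- The escape probability is at least $\min_{\partial D}h$ times its wired value.
- The Green matrix dominates the wired one as a quadratic form. The ratio of the determinants is therefore at least the inverse ratio of the capacities of $\alpha$, which is at least $1/\max_{\partial D}h$.

By Harnack's inequality, the probability of $\alpha$ is at least a constant times its wired value. Inequality (7) completes the proof. ∎

## 5 Application to near-optimal matchings

We work near locations in the bulk, on the event of Proposition 2. The rest of the square contributes $o(n)$ sites. The *cost* of a path will mean its total reduced cost for the prices with zero margins and a uniformly random root. The root lies far from any given location with probability $1-o(1)$. When we apply Proposition 1(a), averaging over the root removes the factor $|C_o|$.

Regularity has two consequences that we use repeatedly.

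First, an arc of reduced cost at most 2 joins sites at distance $O(\theta)$. So for margins at most 2,
$$
\sum_kw^u_{ik}\le\zeta_i:=\theta^2\sum_{0<|x_k-x_i|\le\theta^2}|x_k-x_i|^{-1},\qquad\mathbb E\zeta_i\le\theta^C.\tag{9}
$$

Second, call a primal edge *strong* if $w\ge\theta^{-C}$. Suppose that two components of a spanning forest both cross an annulus of radii $\theta^2$ and $\theta^3$. Some intermediate circle avoids all the very short cell edges. Following this circle, we link the two components by a chain of strong edges inside the annulus, possibly through other components. The same holds at any fixed power of these radii.

### 5.1 Cheap paths are short

**Proposition 8.** *There is $k=k(\tau)$ with the following property. Let $u\le1$ and $\theta^8\le r\le R$. With probability at least $1-R^{-9}$, every path in $B(z,r)$ of cost at most $u/(2k)$ contains at most $\theta^Cr^{5/4}$ sites of girth greater than $u$.*

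*Proof.* Suppose that such a path visits $i_0$ and later $i_1,\dots,i_k$. Suppose also that these sites have girth greater than $u$ and are at mutual distances at least $\theta^5$.

The margins $u/k$ at $i_1,\dots,i_k$ are admissible. In the resulting tree, the branch of $i_0$ visits all $k$ of these sites. Indeed, missing one loses a margin of $u/k$, which exceeds the cost of the path.

Delete the arcs leaving $i_1,\dots,i_k$. Let $d_j$ be the distance from $i_j$ to the nearest other chosen site. Around each $i_j$, two components of the forest cross the annulus of radii $\theta^4$ and $d_j/4$. These annuli are disjoint.

Reconnect the forest by $k$ strong edges inside the inner discs. This changes its weight by a factor at least $\theta^{-Ck}$, and each tree has at most $\theta^{Ck}$ preimages. By Proposition 1, (8) and (9), the probability of the configuration given the sites is at most
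$$\theta^{Ck}\prod_{j=1}^k\zeta_{i_j}d_j^{-3/4}.$$

The variables $\zeta_{i_j}$ involve disjoint sets of sites, and $|x|^{-3/4}$ is locally square integrable in the plane. So the expected number of such tuples is at most $\theta^{Ck}r^{2+5k/4}$.

On the other hand, a path with $M\ge\theta^{C}$ sites of girth greater than $u$ yields at least $(M/2)^{k+1}/(k+1)$ tuples. Apply Markov's inequality with $k\ge13/\tau$. ∎

### 5.2 Few sites end cheap paths

Call a site *$(u,r)$-deep* if it is the end of a path of cost less than $u$ that starts at distance at least $r$ from it.

**Proposition 9.** *Let $u\le1$ and $\theta^8\le r\le R$. On the event of Proposition 2, the expected number of sites per unit area is at most:*

*(a) $\theta^Cu$, for the sites with $g_i\le u$;*

*(b) $\theta^Cr^{-3/4}$, for the $(u,r)$-deep sites with $g_i>u$;*

*(c) $\theta^C(ur^{-3/4}+R^{-3/4})$, for the $(u,r)$-deep sites with $u<g_i\le2u$.*

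*Proof.* (a) Root the tree at $i$. Then $g_i$ is the least reduced cost of an arc leaving $i$. The part of $C_i$ where this is at most $u$ has area at most $u\zeta_i$. Apply Proposition 1(a).

(b) Put the margin $u$ at $i$. The start of the cheap path then belongs to the subtree of $i$. Argue as in Proposition 8, with a single annulus.

(c) First root the tree at $i$. The cheapest cycle through $i$ consists of one short arc and a tree path. By Proposition 6, it leaves $B(x_i,R)$ with probability at most $\theta^CR^{-3/4}$. We discard this event.

Now return to the distant root, and apply Proposition 1(d). Integration over $g_i\in(u,2u]$ gives the factor $u$. It remains to bound the density by $\theta^Cr^{-3/4}$.

Suppose $a\ne i$, and delete the arcs leaving $i$ and $a$. The forest has three components:

- $F_1$ contains $i$, $c$, and a site at distance at least $r$ from $i$;
- $F_2$ contains $a$ and $p(i)$;
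- $F_0$ contains $p(a)$ and the root.

The two deleted arcs carry a weight at most $\zeta_i\zeta'_a$. Here $\zeta'_a$ is the sum of $1/A$ over the triangles of sites within distance $\theta^2$ of $x_a$. By condition 1 of regularity, the means of $\zeta'_a$ and $\zeta_i\zeta'_a$ diverge only logarithmically in $R$, and so are at most $\theta^C$.

Let $d=|x_a-x_i|$, and suppose first that $d\ge\theta^6$. All three components come close to $x_a$ and reach distance $d/2$ from it. Join them by two strong edges near $x_a$. The resulting spanning tree has the following properties, in disjoint regions.

1. Every component of the forest restricted to $B(x_a,d/4)$ reaches the boundary of this disc. The two added edges therefore split the dual tree there into at least three components near $x_a$. So the dual event $\mathcal A_3(x_a;\theta^4,d/8)$ occurs.
2. Both $F_1$ and $F_2$ cross the annulus around $x_i$ of radii $\theta^4$ and $d/4$.
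3. If $d<r/8$, both $F_1$ and $F_0$ cross the annulus around $x_i$ of radii $2d$ and $r/4$.

By Proposition 6 and (8), the probability of these events is at most
$$\theta^C\,d^{-2}\,d^{-3/4}\min\{1,(d/r)^{3/4}\}\le\theta^C\,d^{-2}\,r^{-3/4}.$$
Summing over $a$ with $d\le R$ gives $\theta^Cr^{-3/4}$.

Suppose next that $d<\theta^6$. Both $F_1$ and $F_0$ cross the annulus of radii $\theta^8$ and $r/4$. The component $F_2$ may be small, but its cells have area at least $|C_a|$. It therefore has a nearby boundary edge of conductance at least $\theta^{-C}|C_a|^{1/2}$. Add this edge and one strong edge. By Proposition 1(b), $|C_a|^{-1/2}$ has bounded mean given the sites. So (8) again gives $\theta^Cr^{-3/4}$.

Finally, if $a=i$, there are only two components, and one strong edge suffices. ∎

### 5.3 Proof of the upper bound on $G_n$

Let $\pi$ maximize $\lambda d-\Delta$. Each of its cycles, of length $L$, costs at most $\lambda L$; otherwise it could be dropped.

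Classify the moved sites by girth. For each dyadic $u\in[\lambda\theta^{C_0},1]$, class $u$ consists of the sites with $u<g_i\le2u$, and class 1 also includes all sites with larger girth. Here $C_0$ is a large constant. By Proposition 9(a), the unclassified sites number at most $\theta^C\lambda n$ on average.

Fix a class $u$. A cycle containing one of its sites has $u<\lambda L$. It can therefore be cut into at most $3k\lambda L/u$ paths, each of cost at most $u/(2k)$. In total there are at most $3k\lambda\,d(\pi)/u$ such paths.

Choose
$$r=(u/\lambda)^{4/5}\theta^{-C_1},$$
where $C_1$ is a large constant and $C_0$ is taken large enough that $r\ge\theta^8$. Follow each path until it first reaches distance $2r$ from its start. By Proposition 8, these initial parts together contain at most $d(\pi)/\theta$ sites of class $u$. The exceptions lie in discs where Proposition 2 or Proposition 8 fails, and they contain $O(n/R)$ sites on average.

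Every later site on a path is $(u,r)$-deep. By Proposition 9, the expected number of these sites in class $u$ is at most
$$\theta^Cn\big(ur^{-3/4}+R^{-3/4}\big)\le\theta^Cn\,\lambda^{3/5}.$$

There are $O(\log R)$ classes, so the initial parts account for at most half of $d(\pi)$. Hence $\mathbb E\,d(\pi)\le\theta^C\lambda^{3/5}n$, and
$$G_n(\lambda)\le\theta^C\lambda^{8/5}.$$

### 5.4 Proof of the lower bound on $G_n$

Let $\theta^C\le r\le R^{0.9}$, and fix $z$ in the bulk. We construct a closed walk near $z$ that has many sites and low cost.

*Step 1: a long tree path.* Work under $\mathbb P_0$, given regular prices. Call a tree edge in $B(z,r)$ a *trunk edge* if its two dual endpoints are not connected by the dual tree within distance $r$ of it. Both sides of such an edge extend to distance at least $r/2$. Let $X$ be the number of trunk edges.

Apply Proposition 7 to the dual network, in $\theta^{-C}r^2$ disjoint small discs. This gives
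$$\mathbb EX\ge\theta^{-C}r^{5/4}.$$
Apply Proposition 6 in two disjoint discs. Two edges at distance $d$ are both trunk edges with probability at most $\theta^C(1+d)^{-3/2}$. Hence
$$\mathbb EX^2\le\theta^Cr^{5/2}.$$
So $X\ge\theta^{-C}r^{5/4}$ with probability at least $\theta^{-C}$.

Choose a net of spacing $r/\theta^2$ in $B(z,4r)$, made of sites whose cells have area at least $\theta^{-2}$. Start Wilson's algorithm from this net, rooted at one of its sites. By Proposition 3(b), outside an event of probability $R^Ce^{-c\theta}$, every other branch starting in $B(z,3r)$ joins the resulting subtree within distance $r/\theta$. So all trunk edges lie on paths between net sites.

The net has at most $\theta^C$ sites. By Proposition 1(a), rooting at $q$ multiplies $\mathbb P_0$ by $|C_q|$. We can therefore choose two sites $p,q\in B(z,5r)$, as functions of the sites alone, with the following property. With probability at least $\theta^{-C_2}$, the shortest path from $p$ to $q$ has at least $\theta^{-C}r^{5/4}$ sites. Here $C_2$ is an absolute constant.

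*Step 2: the round trip is local.* Root the tree at $q$, and then at $p$. By Proposition 6, the two shortest paths between $p$ and $q$ stay in $B(z,r\theta^{C_3})$, outside an event of probability $\theta^{C-3C_3/4}$.

*Step 3: the round trip is cheap.* Consider the polygonal path from a uniform point of $C_p$ to a uniform point of $B(z,r)$, and on to a uniform point of $C_q$. Its mean fluxes through the cell edges define a unit flow from $p$ to $q$ in the primal network. The density of the path is $O(|C_p|^{-1/2})$ near $C_p$ and decays like the inverse distance, and likewise for $q$. By (2) and Thomson's principle,
$$R_{\rm eff}(p,q)\le\theta^C\big(|C_p|^{-1}+|C_q|^{-1}\big).$$
By Proposition 1(c) and Markov's inequality, $\kappa_{pq}\le\theta^{C_4}$ outside an event of probability $\theta^{C-C_4}$.

*Step 4: conclusion.* Take $C_3$ and $C_4$ large. With probability at least $\theta^{-C}$, the disc $B(z,r\theta^{C_3})$ contains a closed walk of cost at most $\theta^C$. This walk visits at least $\theta^{-C}r^{5/4}$ sites, each at most twice.

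Place $\theta^{-C}n/r^2$ disjoint such discs in the bulk. Give weight $1/2$ to each closed walk obtained, and leave the remaining mass on the diagonal. The result is a doubly stochastic matrix. By Birkhoff's theorem, some permutation has at least as large a value of $\lambda d-\Delta$.

None of the exponents above depends on $r$. Choose $r=\lambda^{-4/5}\theta^{C_5}$, with $C_5$ so large that each closed walk contributes at least 1. Then
$$G_n(\lambda)\ge\theta^{-C}r^{-2}\ge\theta^{-C}\lambda^{8/5}.$$

Since $\theta=\lambda^{-\tau}$ and $\tau$ is arbitrary, the theorem follows. ∎

## 6 Conclusion and Future Research

We have shown that changing a fraction $\delta$ of the planar optimal assignment costs $\delta^{8/3+o(1)}$ per agent. The exponent comes from the two-arm exponent $3/4$ of the uniform spanning tree. The three-arm exponent $2$ is what prevents small rearrangements from combining into a cheaper large one.

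Some questions remain. Our upper bound on $e_n(\delta)$ constrains the number of changed pairs on average, and we have not proved its sample-by-sample version. We have also not removed the $o(1)$ from the exponent. Finally, Proposition 1 has an analogue in every dimension, which suggests that in dimension three the exponent is again determined by the growth exponent of loop-erased random walk.
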